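\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsfonts}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\U}{\dot{\mathbf U}}
\newcommand{\B}{\dot{\mathbf B}}
\newcommand{\cU}{\mathcal U}
\newcommand{\tU}{\widetilde{\mathcal U}}
\newcommand{\cM}{\mathcal M}
\newcommand{\cD}{\mathcal D}
\newcommand{\bc}{\mathbf c}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\sh}[1]{\langle #1\rangle}

\begin{document}

\title{Cells in quantum Kac--Moody algebras}
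\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend Lusztig's theory of cells from modified quantum groups of finite and affine type to all symmetrizable Kac--Moody types. We prove that the $a$-function is finite, show that each left cell contains exactly one distinguished element, and construct the asymptotic ring. The main step is to show that in every symmetric type the indecomposable $1$-morphisms of the Kac--Moody $2$-category give the canonical basis, as Webster expected, and satisfy a relative hard Lefschetz theorem.
\end{abstract}

\maketitle

\section{Introduction}

A basis of an algebra singles out the ideals which it spans, and these ideals cut the basis into cells. For the Kazhdan--Lusztig basis of a Hecke algebra the cells are controlled by the $a$-function and the distinguished involutions, and the leading terms of the structure constants define an asymptotic ring \cite{L87}. In \cite{L95} Lusztig isolated three properties, P1, P2 and P3, which make such a theory possible. He proved them for the canonical basis $\B$ of a modified quantum group $\U$ of finite type, and conjectured them in affine type.

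The conjectures were proved for affine $\mathfrak{sl}_n$ by McGerty \cite{M}, using the affine $q$-Schur algebra, and for all affine types by Beck and Nakajima \cite{BN}, using extremal weight modules. Both proofs depend on an explicit description of the cells. No such description is available in indefinite type, and to our knowledge even the finiteness of the $a$-function was unknown there.

In this paper we treat all symmetrizable types (Theorem \ref{main}). We attach to each two-sided cell $\bc$ an integer $N(\bc)$, which increases strictly as one moves down the order on cells, and prove that
\[
a(b)=N(\bc)-q(\lambda)\qquad (b\in\bc1_\lambda),
\]
where $q$ is half the square length. We show that every left cell contains exactly one distinguished element, characterized by the inner product as in \cite{M}. Properties P1 and P3 hold in all types. Property P2 holds in symmetric type, and in general it holds after changing the signs of some distinguished elements. We do not give a list of the cells. Example \ref{hyp} shows that the affine parametrization breaks down, and Remark \ref{open} says what remains open.

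We first work in symmetric type, with the Kac--Moody $2$-category $\cU$ of Khovanov--Lauda and Rouquier. We prove that its indecomposable $1$-morphisms give $\B$ (Theorem \ref{mixed}). Webster \cite{W15} proved this in finite type and suggested that it holds in general, and Lee \cite{Le} has recently matched the two crystals. Our proof is a categorical form of the thickening method of Fang and He \cite{FH1,FH2}, who used it to establish positivity properties of $\B$. It also yields a relative hard Lefschetz theorem, which takes the place of the boundedness of $a$ used in \cite{L87}. For Soergel bimodules, the link between hard Lefschetz and asymptotic rings is due to Elias, Williamson and Ostrik (see \cite{EW}). Our use of adjunctions to study distinguished elements is modelled on \cite{MM,MMMTZ}, which deal with finitely many indecomposables. We reach the non-symmetric types by folding, as Lusztig does for Hecke algebras in \cite[Chapter 16]{L03}.

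Let us fix the terminology. Write $xy=\sum_z c_{x,y}^z z$ for $x,y\in\B$, and let $\deg$ denote the degree in $v$. The preorder $\preceq_L$ is generated by the relations $z\preceq_L y$ for $c_{x,y}^z\ne0$. The preorder $\preceq_R$ is defined symmetrically, and $\preceq_{LR}$ is generated by both. Their equivalence classes are the left, right and two-sided \textit{cells}. The span $\U_\bc$ of a two-sided cell $\bc$ is a subquotient bimodule of $\U$. For $b\in\bc$ set
\[
a(b)=\sup\{\deg c_{b,y}^z\colon y,z\in\bc\}.
\]
Property P1 says that $a$ is finite and constant on each set $\bc1_\lambda$. The \textit{asymptotic ring} $J_\bc$ then has a $\Z$-basis $\{t_b\colon b\in\bc\}$, the coefficient of $t_z$ in $t_xt_y$ being that of $v^{a(x)}$ in $c_{x,y}^z$. Property P2 says that some of the $t_b$ form a generalized unit: they are orthogonal idempotents, and every basis element is fixed by one of them on the left and by one on the right. Property P3 says that the left and right actions on $\U_\bc$ still commute when $v$ is replaced, in one of them, by a new indeterminate.

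\section{The quantum group and its categorification}\label{setup}

We follow \cite{L93}. Fix a Cartan datum $(I,\cdot)$ and a root datum, with weight lattice $X$ and simple roots $\alpha_i$. We assume given a function $q\colon X\to\Z$ with
\begin{equation}\label{q}
q(\lambda+\alpha_i)-q(\lambda)=\tfrac{i\cdot i}{2}\bigl(\langle i,\lambda\rangle+1\bigr).
\end{equation}
Up to a constant on each coset of the root lattice, $q$ is half the square length. It exists whenever the $\alpha_i$ are linearly independent, and also for the level zero affine data of \cite{L95,M,BN}.

Let $\mathcal A=\Z[v,v^{-1}]$, and let $\mathbf B$ be the canonical basis of $\mathbf f$. The basis $\B$ consists of the bar-invariant elements $b_1\diamondsuit_\lambda b_2$ with $b_1,b_2\in\mathbf B$, and
\begin{equation}\label{tri}
b_1^+b_2^-1_\lambda\in b_1\diamondsuit_\lambda b_2+\sum\mathcal A\,(b_1'\diamondsuit_\lambda b_2').
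\end{equation}
The sum is over the \textit{lower} pairs, those for which $|b_1|-|b_1'|=|b_2|-|b_2'|$ is a nonzero element of $\mathbb N[I]$ \cite[25.2]{L93}. The anti-automorphism $\sharp$ which fixes each $1_\lambda$ and exchanges $E_i$ and $F_i$ preserves $\B$ (\cite[4.3]{K}, \cite[3.7]{L95}).

The inner product of \cite[26.1.2]{L93} satisfies $(b,b')\in\delta_{b,b'}+v^{-1}\Z[[v^{-1}]]$ for $b,b'\in\B$. Conversely, a bar-invariant element of ${}_{\mathcal A}\U$ whose square length lies in $1+v^{-1}\Z[[v^{-1}]]$ belongs to $\pm\B$ \cite[26.3.1]{L93}. For $b\in\B1_\lambda$ put $\tau(b)=(1_\lambda,b)$, so that $\tau(b^\sharp)=\tau(b)$. By \eqref{q}, the adjunction property of the inner product reads
\begin{equation}\label{inp}
(x^\sharp,y)=v^{q(\kappa)-q(\lambda)}\sum_b c_{x,y}^b\,\tau(b),\qquad x\in1_\lambda\B1_\kappa,\ y\in1_\kappa\B1_\lambda.
\end{equation}

The basis of $\U1_\lambda$, its inner product and the action on it depend on $\lambda$ only through the integers $\langle i,\lambda\rangle$. Until section \ref{cellsU} we therefore take the $\alpha_i$ to be linearly independent, and work with one coset of the root lattice.

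\bigskip

From here until section \ref{fold} we assume $i\cdot i=2$ for all $i$. Choose a quiver with $m_{ij}$ arrows from $i$ to $j$, where $m_{ij}+m_{ji}=-i\cdot j$ for $i\neq j$, and put $Q_{ij}(s,t)=(t-s)^{m_{ij}}(s-t)^{m_{ji}}$. Let $\cU$ be the Karoubi envelope of the graded Kac--Moody $2$-category over $\C$ with these parameters \cite{KL,R08,Br}, in its cyclic presentation \cite{BHLW}. Its $1$-morphisms are summands of sums of shifts of words in the $E_i$ and $F_i$. We write $\Hom^k$ for the $2$-morphisms of degree $k$, with $\Hom^k(P,Q\sh j)=\Hom^{k+j}(P,Q)$, and $\Hom^\bullet=\bigoplus_k\Hom^k$. Horizontal composition is written as juxtaposition. We need the following facts.

\begin{itemize}
\item[(U1)] Given two words, choose for each admissible matching of their endpoints a diagram with the fewest crossings. Add any number of dots at a fixed point of each strand, and any monomial in the bubbles in the rightmost region. The resulting diagrams form a basis of $\Hom^\bullet$. The ring $\End^\bullet(1_\lambda)$ of bubbles is polynomial, with one generator of each degree $2,4,\ldots$ for each $i\in I$. This is the non-degeneracy conjecture of \cite{KL}, proved in \cite{W16}.

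\item[(U2)] Consequently \cite{KL}, $\cU$ is Krull--Schmidt, each $\Hom^\bullet$ is bounded below, and $K_0(\cU)={}_{\mathcal A}\U$ with $[P\sh1]=v[P]$. Moreover
\[
\sum_k v^{-k}\dim\Hom^k(P,Q)=\pi\cdot(\overline{[P]},[Q]),
\]
where $\pi\in1+v^{-1}\mathbb N[[v^{-1}]]$ is the graded dimension of $\End^\bullet(1_\lambda)$.

\item[(U3)] Every $1$-morphism $P$ has left and right adjoints. If $P$ is indecomposable, their classes are powers of $v$ times $\overline{[P]}{}^\sharp$. Turning diagrams upside down and reversing orientations gives a duality $\psi$, which preserves horizontal composition and induces the bar involution.

\item[(U4)] The diagrams of dots and crossings between words in the $F_i$ form the KLR algebra. Its graded projective modules are monoidally equivalent to sums of shifts of Lusztig's perverse sheaves on the representation spaces of the quiver, and the dots become first Chern classes of tautological line bundles \cite{VV,R12}.
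\end{itemize}

Call a $1$-morphism \textit{pure} if it is a self-dual indecomposable summand of a shift of a word in the $F_i$. By (U1) and (U4), the pure $1$-morphisms have classes $b^-1_\lambda$ with $b\in\mathbf B$, and any two of them satisfy
\begin{equation}\label{pos}
\Hom^k(P,Q)=0\quad(k<0),\qquad \dim\Hom^0(P,Q)=\begin{cases}1&P\cong Q,\\0&\text{otherwise.}\end{cases}
\end{equation}

\section{The canonical basis in $\cU$}

We reduce questions about arbitrary $1$-morphisms to questions about pure ones. The idea of adding a vertex and then passing to an extremal weight vector comes from \cite{FH1}.

\begin{lemma}\label{thick}
Let $\Sigma$ be a finite set of $1$-morphisms with source $\lambda$. One can add a vertex $\infty$ to the quiver so that the resulting $2$-category $\tU$ has the following property. For some weight $\zeta$ there is a quotient $\cM$ of $\tU1_\zeta$, to which $\psi$ and the left action of $\tU$ descend, with self-dual objects $\xi,\xi'$ such that:
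\begin{enumerate}
\item For $P,Q\in\Sigma$, the map $f\mapsto f\xi$ extends to a surjection
\[
\Hom^\bullet_\cU(P,Q)\otimes S\longrightarrow\Hom^\bullet_\cM(P\xi,Q\xi),
\]
which is compatible with composition and bijective in degrees $\le0$. Here $S$ is a polynomial ring on generators of positive degree.
\item The functor $Y\mapsto Y\xi'$ from $\tU$ to $\cM$ is full.
\item For $P\in\Sigma$, the object $P\xi$ is a summand of a sum of shifts of objects $F_{j_1}\cdots F_{j_r}\xi'$ with $j_s\in I\cup\{\infty\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that $\Sigma$ consists of shifts of words. Join $\infty$ to every $i\in I$ by $M$ arrows, where $M$ is large. Set $\langle\infty,\lambda\rangle=0$ and $\zeta=\lambda+\alpha_\infty$. Then $\langle i,\zeta\rangle=\langle i,\lambda\rangle-M<0$ for $i\in I$. Let $\cM$ be the quotient of $\tU1_\zeta$ by the morphisms which factor through sums of objects $YF_i1_\zeta$ with $i\in I$. This is again a Krull--Schmidt category, so an object of $\cM$ is determined by its class in $K_0(\cM)$. Let $o$ be the image of $1_\zeta$, and put $\xi=F_\infty o$.

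In a basis diagram $PF_\infty1_\zeta\to QF_\infty1_\zeta$ the strand of colour $\infty$ runs down the right-hand side and crosses nothing. Sliding a bubble across it changes the bubble only by a nonzero scalar and by terms with dots on that strand. So (U1) gives
\[
\Hom^\bullet_{\tU}(PF_\infty,QF_\infty)=\Hom^\bullet_\cU(P,Q)\otimes S,
\]
where $S$ is generated by the dot and the bubbles of colour $\infty$.

By adjunction, a morphism in this space which factors through $YF_i1_\zeta$ has the form $h\circ(PF_\infty\,\mathrm{cup})$. Here $\mathrm{cup}\colon1_\zeta\to E_iF_i1_\zeta$ has degree $M+1-\langle i,\lambda\rangle$, and $h\colon PF_\infty E_iF_i1_\zeta\to QF_\infty1_\zeta$. In a basis diagram for $h$, either the last two endpoints are joined by a cap, or the strand from $F_i$ crosses the strand of colour $\infty$ in degree $M$. In both cases, erasing everything of colour $\infty$ leaves a diagram $PE_iF_i1_\lambda\to Q$ whose degree is smaller by at least $M$. The degrees of the latter diagrams are bounded below independently of $M$. Hence for large $M$ nothing of degree $\le0$ is killed in $\cM$. This proves (1).

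For $i\in I$ we have $F_io=0$. If $n=-\langle i,\zeta\rangle$, the commutation relations give $F_i^{(n+1)}E_i^{(n+1)}o=0$, and so $E_i^{(n+1)}o=0$ by adjunction. Thus $[o]$ generates an integrable lowest weight module for the original quantum group.

Call an object \textit{extremal} if it is obtained from $o$ by a sequence of steps
\[
\xi'\longmapsto\xi''=E_i^{(n)}\xi',\qquad i\in I,\quad n=-\langle i,\operatorname{wt}\xi'\rangle>0.
\]
Extremal objects are self-dual, and their weights are extremal weights of that module. So an extremal object $\xi'$ is killed by $F_i$ if $\langle i,\operatorname{wt}\xi'\rangle\le0$, and by $E_i$ if $\langle i,\operatorname{wt}\xi'\rangle\ge0$. In each step there is therefore an isomorphism $\alpha\colon F_i^{(n)}\xi''\to\xi'$.

We claim that (2) holds for every extremal object. It holds for $o$. Suppose it holds for $\xi'$, and let $\kappa$ be the weight of $\xi''$. We have $E_i^{(n)}F_i^{(n)}1_\kappa\cong1_\kappa\oplus Z$, where $Z$ is a sum of shifts of $F_i^{(k)}E_i^{(k)}1_\kappa$ with $k>0$. Let $s$ and $p$ be the inclusion of $1_\kappa$ and the projection onto it. As $Z\xi''=0$, the maps $s\xi''$ and $p\xi''$ are mutually inverse. Every morphism $Y\xi''\to Y'\xi''$ is of the form $f\xi'$ with $f\colon YE_i^{(n)}\to Y'E_i^{(n)}$. Put
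\[
g=(Y'p)\circ(fF_i^{(n)})\circ(Ys)\colon Y\to Y'.
\]
Then $g\xi''=(Y'\beta)^{-1}\circ f\xi'\circ(Y\beta)$, where $\beta=(E_i^{(n)}\alpha)\circ s\xi''$ is an automorphism of $\xi''$ independent of $f$. So the $g\xi''$ exhaust all morphisms, proving the claim.

Say that an object is \textit{below} $\xi'$ if it has the form described in (3). This property is preserved by every $F_j$. It is preserved by $E_i$ when $E_i\xi'=0$, because $E_iF_jY$ is a summand of the sum of $F_jE_iY$ and some shifts of $Y$. If $E_i\xi'\neq0$, we first replace $\xi'$ by $\xi''$. Then $E_i\xi''=0$, and everything below $\xi'$ is below $\xi''$. Starting from $o$ and reading the words $PF_\infty$ letter by letter, one after another, we reach an extremal object satisfying (3).
\end{proof}

The same proof, with diagrams reflected from left to right, gives a mirror version for $1$-morphisms with a common target, in which $\tU$ acts on the right.

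We note two consequences of (1), for indecomposable $P,Q\in\Sigma$. First, $\End^0(P\xi)$ is an extension of $\End^0(P)$ by a nilpotent ideal, so $P\xi$ is indecomposable. Second, if $P\xi\cong Q\xi\sh k$ then $P\cong Q\sh k$. To see this, lift the isomorphism and its inverse, observe that the two composites have degree $0$ and so are identities, and set the generators of $S$ equal to zero.

\begin{theorem}\label{mixed}
Every indecomposable $1$-morphism of $\cU$ has a unique self-dual shift. The self-dual indecomposables satisfy \eqref{pos}, and their classes are the elements of $\B$.
\end{theorem}

\begin{proof}
Let $P$ be indecomposable, and apply Lemma \ref{thick} to $\{P,\psi P\}$. By (2), the nonzero objects $\mathbf p\xi'$ with $\mathbf p$ pure are indecomposable, self-dual, and satisfy \eqref{pos}. By (3), $P\xi\cong\mathbf p\xi'\sh k$ for some $\mathbf p$ and $k$. Applying $\psi$ gives $(\psi P)\xi\cong\mathbf p\xi'\sh{-k}$. So $P\cong(\psi P)\sh{2k}$, and $P\sh{-k}$ is self-dual. Uniqueness is clear, as $\End^\bullet(P)$ is bounded below.

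Now let $P,Q$ be self-dual indecomposables, and apply the lemma to $\{P,Q\}$. By self-duality, $P\xi\cong\mathbf p\xi'$ and $Q\xi\cong\mathbf q\xi'$ with no shifts. Hence \eqref{pos} for $P,Q$ follows from (1).

By (U2), $[P]$ is bar-invariant of square length in $1+v^{-1}\Z[[v^{-1}]]$, so $[P]\in\pm\B$. These classes form a basis, so each element of $\B$ occurs with one sign. The sign is positive by \eqref{tri}, since $b_1^+b_2^-1_\lambda$ is the class of a $1$-morphism.
\end{proof}

From now on we identify $\B$ with the set of self-dual indecomposables. For $z\in\B$ let $L_z(Y)$ be the graded multiplicity space of $z$ in $Y$, that is, $\Hom^\bullet(z,Y)$ modulo the radical. Thus
\[
c_{x,y}^z=\sum_kv^{-k}\dim L^k_z(xy).
\]

For a word $Y$, define $\eta_Y\in\End^2(Y)$ to be the sum of the dots on the upward strands minus the sum of the dots on the downward strands. It commutes with dots, crossings, cups and caps. So it defines a natural endomorphism of every $1$-morphism, and $\eta_{YY'}=\eta_YY'+Y\eta_{Y'}$. By naturality and \eqref{pos}, $\eta_{YY'}$ acts as zero on $L_z(YY')$. We write $\eta$ for the operator on $L_z(YY')$ induced by $Y\eta_{Y'}$, or equally by $-\eta_YY'$.

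\begin{theorem}\label{HL}
For $x,y,z\in\B$ and $k\ge0$, the map $\eta^k\colon L_z^{-k}(xy)\to L_z^k(xy)$ is an isomorphism.
\end{theorem}

\begin{proof}
Suppose first that $x$ and $y$ are pure. Under (U4), $xy$ is the direct image of a simple perverse sheaf along the projective map which forgets a subrepresentation \cite[9.2]{L93}. Up to sign, $\eta$ is the first Chern class of the determinant of the tautological bundle, which is ample on the fibres. So the statement is the relative hard Lefschetz theorem \cite[6.2.10]{BBD}.

In general, apply Lemma \ref{thick} to the set consisting of $y$, $z$ and the summands of $xy$. As above, $y\xi\cong\mathbf y\xi'$ and $z\xi\cong\mathbf z\xi'$ with $\mathbf y,\mathbf z$ pure. Compute the multiplicity space of $z\xi\cong\mathbf z\xi'$ in $xy\xi\cong x\mathbf y\xi'$. By the consequences of (1), it is $L_z(xy)$. It is also $L_{\mathbf z}(x\mathbf y)$, because the full functor in (2) sends distinct indecomposables to distinct indecomposables or to zero. The resulting isomorphism $L_z(xy)\cong L_{\mathbf z}(x\mathbf y)$ commutes with $\eta_x$.

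By (U1), $x$ is still a self-dual indecomposable in $\tU$. So we may assume that $y$ is pure. The mirror version of the lemma now replaces $x$ by a pure $1$-morphism. It leaves $y$ unchanged, and gives an isomorphism of multiplicity spaces commuting with $\eta_y$. This reduces us to the first case.
\end{proof}

\section{Distinguished elements in $\cU$}

\begin{definition}
For $z\in\B$ set
\[
N(z)=\sup\{\deg c_{x,y}^z+q(\kappa)\colon \kappa\in X,\ x\in\B1_\kappa,\ y\in1_\kappa\B\}.
\]
\end{definition}

Clearly $N(z^\sharp)=N(z)$. We do not yet know that $N(z)$ is finite.

\begin{lemma}\label{mono}
If $z'\preceq_{LR}z$ then $N(z')\ge N(z)$.
\end{lemma}

\begin{proof}
Using $\sharp$, we may assume that a shift of $z'$ is a summand of $uz$ with $u\in\B$. Suppose $\deg c_{x,y}^z=k\geq 0$. By Theorem \ref{HL}, $\id_z$ factors through the endomorphism $x\eta_y^k$ of $xy$. Therefore $\id_{z'}$ factors through $ux\eta_y^k$. This map is block diagonal for any decomposition of $ux$, so $\eta^k\ne0$ on $L_{z'}(x'y)$ for some summand $x'$ of $ux$. As $c_{x',y}^{z'}$ is bar-invariant, its degree is at least $k$.
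\end{proof}

Next we use the inner product, following the argument of Springer and Lusztig as adapted in \cite[section 3]{M}. Multiply \eqref{inp} by $\pi$. By (U2) and Theorem \ref{mixed}, every term on the right has nonnegative coefficients, while the left side lies in $\delta_{x^\sharp,y}+v^{-1}\mathbb N[[v^{-1}]]$. Hence, for $b\in1_\lambda\B1_\lambda$,
\begin{equation}\label{ineq}
\deg c_{x,y}^b+q(\kappa)+\deg\tau(b)\le q(\lambda).
\end{equation}
For a given $y$, equality holds for exactly one pair $(x,b)$. This pair has $x=y^\sharp$, and we write $b=d(y)$. The leading coefficients of $c_{y^\sharp,y}^{d(y)}$ and $\tau(d(y))$ are both $1$. In particular, for $d=d(y)$,
\[
N(d)=q(\lambda)-\deg\tau(d)<\infty,
\]
and the lowest degree part of $\Hom^\bullet(1_\lambda,d)$ is spanned by a single map $\iota$, of degree $N(d)-q(\lambda)$.

\begin{lemma}\label{rigid}
If $d(y)=d$, there is a map $m_y\colon yd\to y$ with $m_y\circ(y\iota)=\id_y$. If $d(w^\sharp)=d$, there is a map $m'_w\colon dw\to w$ with $m'_w\circ(\iota w)=\id_w$. Moreover $N(y)=N(d(y))$.
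\end{lemma}

\begin{proof}
Let $y\in1_\kappa\B1_\lambda$. By (U3) and \eqref{pos}, the unit of adjunction $1_\lambda\to y^\sharp y$ spans the lowest degree part of $\Hom^\bullet(1_\lambda,y^\sharp y)$. By the equality case of \eqref{ineq}, this part comes from a single summand of $y^\sharp y$, which is a shift of $d$. So the unit factors through $\iota$. The zigzag identity, which writes $\id_y$ as a composite $y\to yy^\sharp y\to y$, now gives $m_y$. The other zigzag identity gives $m'_w$.

Thus a shift of $y$ is a summand of $yd$, and a shift of $d$ is a summand of $y^\sharp y$. The last claim follows from Lemma \ref{mono}.
\end{proof}

We collect what has been proved in a form which makes sense in any type.

\begin{prop}\label{ABC}
The function $N\colon\B\to\Z$ has the following properties.
\begin{itemize}
\item[(A)] $N(z^\sharp)=N(z)$. If $x\in\B1_\kappa$ and $c_{x,y}^z\ne0$, then $N(z)\geq N(x)$, $N(z)\geq N(y)$ and $\deg c_{x,y}^z\le N(z)-q(\kappa)$. Let $\gamma_{x,y}^z$ be the coefficient of $v^{N(z)-q(\kappa)}$ in $c_{x,y}^z$.
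\item[(B)] If $b\in\B1_\lambda$ then $\deg\tau(b)\le q(\lambda)-N(b)$. Let $n_b$ be the coefficient of $v^{q(\lambda)-N(b)}$ in $\tau(b)$, and let $\cD=\{b\colon n_b\ne0\}$.
\item[(C)] For each $y$ there is exactly one pair $(x,d)\in\B\times\cD$ with $\gamma_{x,y}^d\ne0$. It satisfies $x=y^\sharp$, $N(d)=N(y)$ and $\gamma_{x,y}^d=n_d=\pm1$. We write $d=d(y)$.
\end{itemize}
In symmetric type, $n_d=1$ in {\rm(C)}. \hfill$\square$
\end{prop}

We call the elements of $\cD$ \textit{distinguished}. The next result uses nothing but (A)--(C), and the argument is that of \cite{L87}.

\begin{cor}\label{cyc}
We have the following properties.
\begin{enumerate}
\item $\sum_z\gamma_{x,y}^z\gamma_{z,w}^u=\sum_z\gamma_{y,w}^z\gamma_{x,z}^u$, both sums being over $z$ with $N(z)=N(u)$.
\item $\gamma_{x,y}^z=\gamma_{y,z^\sharp}^{x^\sharp}$. If this is nonzero, then $d(x^\sharp)=d(z^\sharp)$, $d(x)=d(y^\sharp)$ and $d(y)=d(z)$.
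\item If $d\in\cD$ then $d=d^\sharp=d(d)$. Moreover $\gamma_{y,d}^z=n_d$ if $y=z$ and $d(y)=d$, and $\gamma_{y,d}^z=0$ otherwise.
\end{enumerate}
\end{cor}

\begin{proof}
For (1), compare the coefficients of $u$ in $(xy)w$ and $x(yw)$. Only elements $z$ with $N(z)\le N(u)$ contribute. If $x\in\B1_\kappa$ and $y\in\B1_{\kappa'}$, take the terms of degree $2N(u)-q(\kappa)-q(\kappa')$.

Suppose $\gamma_{x,y}^z\ne0$, and apply (1) with $w=z^\sharp$ and $u=d(z^\sharp)$. By (C) the left side is $n_u\gamma_{x,y}^z$. The right side vanishes unless $d(x^\sharp)=u$, and then it is $n_u\gamma_{y,z^\sharp}^{x^\sharp}$. The substitution $(x,y,z)\mapsto(y,z^\sharp,x^\sharp)$ has order three, so (2) follows.

The map $\sharp$ preserves $\cD$, and $\gamma_{x,y}^z=\gamma_{y^\sharp,x^\sharp}^{z^\sharp}$. So the uniqueness in (C) gives $d(y)^\sharp=d(y)$. By (2) we have $\gamma_{y,d}^z=\gamma_{z^\sharp,y}^{d^\sharp}$, and (C) gives the formula in (3). Finally let $d'=d(d)$. Then $\gamma_{d,d'}^d\ne0$, so (C) gives $d=d'^\sharp=d'$.
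\end{proof}

\section{Cells in $\cU$}

Two further properties are needed. The second says that the left action of $\U$ commutes with right multiplication in the asymptotic ring.

\begin{prop}\label{DE}
Let $x,y\in\B$.
\begin{itemize}
\item[(D)] If $c_{x,y}^z\ne0$ and $N(z)=N(y)$, then $d(z)=d(y)$.
\item[(E)] If $N(y)=N(w)=N(u)$, then
\[
\sum_zc_{x,y}^z\gamma_{z,w}^u=\sum_z\gamma_{y,w}^zc_{x,z}^u,
\]
both sums being over $z$ with $N(z)=N(y)$.
\end{itemize}
\end{prop}

\begin{proof}
Let $y\in\B1_\kappa$, $d=d(y)$ and $a=N(y)-q(\kappa)$. We work modulo the $2$-morphisms which factor through sums of shifts of elements $b$ with $N(b)>N(y)$. By Lemma \ref{mono} they form a two-sided ideal. The remaining elements of $\B$ stay indecomposable and satisfy \eqref{pos}.

Let $z\in\B1_\kappa$ and $w\in1_\kappa\B$ have $N(z)=N(w)=N(y)$. In the quotient, $zw$ is a sum of objects $u\sh j$ with $N(u)=N(y)$ and $|j|\le a$. Let
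\[
p\colon zw\longrightarrow T(z,w)=\bigoplus_u u\sh{-a}^{\oplus\gamma_{z,w}^u}
\]
be the projection onto the summands with $j=-a$. By \eqref{pos}, there are no maps $zw\to u$ of degree less than $-a$. Those of degree $-a$ factor through $p$, and so do the endomorphisms of $zw$ of degree $-2a$. In particular, by Corollary \ref{cyc}(3), a nonzero map $zd\to z'$ of degree $-a$ exists only if $z=z'$ and $d(z)=d$. It is then a multiple of $m_z$.

Write $xy=\bigoplus_jZ_j\sh j$, where each $Z_j$ is a sum of unshifted elements of $\B$. The map $xm_y\colon xyd\to xy$ has degree $-a$, so its component $Z_j\sh jd\to Z_{j'}\sh{j'}$ vanishes for $j'<j$. It is left inverse to the block diagonal map $xy\iota$. Hence its diagonal block $Z_jd\to Z_j$ is left inverse to $Z_j\iota$. It follows that every summand $z$ of $Z_j$ has $d(z)=d$, which is (D), and that the diagonal block is the direct sum of the maps $m_z$.

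If $d(w^\sharp)\ne d$, both sides of (E) vanish by (D) and Corollary \ref{cyc}(2). So let $d(w^\sharp)=d$. The spaces $L_w^{\pm a}(dw)$ are lines. By Theorem \ref{HL} there is a unique $\delta\colon w\to dw$ of degree $-a$ such that $s=(d\eta_w^a)\circ\delta$ satisfies $m'_w\circ s=\id_w$. For each $z$ with $d(z)=d$ define
\[
e_z=(m_zw)\circ(zs)=(z\eta_w^a)\circ(m_zw)\circ(z\delta)\in\End^0(zw).
\]

We claim that $e_z$ is an idempotent whose image is mapped isomorphically onto $T(z,w)$ by $p$. Let $f\colon zw\to u$ have degree $-a$. Since $m_z$ is the projection of $zd$ onto $T(z,d)=z\sh{-a}$, every map $zdw\to u$ of degree $-2a$ factors through $m_zw$. Thus $f\circ(zm'_w)=f'\circ(m_zw)$ for some $f'$, and composing with $z\iota w$ shows that $f'=f$. Therefore
\[
f\circ e_z=f\circ(zm'_w)\circ(zs)=f,
\]
and so $p\circ e_z=p$. On the other hand $(m_zw)\circ(z\delta)$ has degree $-2a$, so $e_z=g\circ p$ for some $g$. Then $p\circ g=\id$, and the claim follows.

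Now consider the idempotent $xe_y=(xm_yw)\circ(xys)$ of $xyw$. Its image is isomorphic to $xT(y,w)$, so its graded rank on $L_u(xyw)$ is $v^{-a}$ times the right side of (E). By the description of $xm_y$ above, $xe_y$ is block triangular with respect to $xyw=\bigoplus_jZ_j\sh jw$, and its diagonal blocks are sums of the $e_z$. So its graded rank is also $v^{-a}$ times the left side of (E).
\end{proof}

\section{Folding}\label{fold}

Now let $(I,\cdot)$ be any Cartan datum. By \cite[12.1.1, 14.1.2]{L93} there is a quiver with vertex set $\hat I$ and an automorphism $\sigma$, such that $I$ is the set of $\sigma$-orbits, no arrow joins two vertices of one orbit, and the form on $\Z[I]$ is the restriction of the symmetric form on $\Z[\hat I]$. Fix a weight $\lambda$, and set $\langle j,\lambda\rangle=\langle i,\lambda\rangle$ for $j\in i$. Then $\lambda+\Z[I]$ is the set of $\sigma$-fixed weights in $\lambda+\Z[\hat I]$, and $q$ extends to the larger set.

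Let $\cU$ be the $2$-category of this quiver, with the bubble parameters of \cite{BHLW} equal to $1$ at $\lambda$. Then $\sigma$ acts on $\cU$ by relabelling strands. An \textit{equivariant structure} on a $1$-morphism $Y$ between fixed weights is an isomorphism $\sigma Y\to Y$ of degree zero and finite order. Such structures give actions of $\sigma$ on morphism spaces and multiplicity spaces. Let $\pi_\sigma\in1+v^{-1}\Z[[v^{-1}]]$ be the graded trace of $\sigma$ on $\End^\bullet(1_\lambda)$.

\begin{prop}\label{trace}
There is a bijection $b\mapsto\hat b$ from $\B$ to the set of $\sigma$-stable self-dual indecomposables of $\cU$ between fixed weights, and there are equivariant structures on the $\hat b$, such that
\[
c_{x,y}^z=\sum_kv^{-k}\tr\bigl(\sigma,L^k_{\hat z}(\hat x\hat y)\bigr),\qquad
\pi_\sigma\,\tau(b)=\sum_kv^{-k}\tr\bigl(\sigma,\Hom^k(1_\kappa,\hat b)\bigr)
\]
for all $x,y,z\in\B$ and $b\in1_\kappa\B1_\kappa$.
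\end{prop}

\begin{proof}
Let $K$ be the twisted Grothendieck ring of \cite[Chapter 11]{L93}, with scalars extended to $\C(v)$. It has a basis indexed by the stable self-dual indecomposables, each with a chosen equivariant structure. The coefficients of the class of an equivariant $1$-morphism are the graded traces of $\sigma$ on its multiplicity spaces. Graded traces on $\Hom^\bullet$ define a form $\langle\,,\rangle$ on $K$. It is linear in the second variable, and semilinear in the first for $v\mapsto v^{-1}$ and complex conjugation. The basis is almost orthonormal by Theorem \ref{mixed}.

For $i\in I$ put $F_i=\prod_{j\in i}F_j$ and $E_i=\prod_{j\in i}E_j$. The factors commute by means of crossings, which give equivariant structures for which the cups and caps between $E_i$ and $F_i$ are equivariant.

We use Lusztig's folding theorem \cite[13.2.11, 14.2.3]{L93}, transported by (U4); see also \cite{Mc}. It says that $\theta_i\mapsto[F_i]$ defines a homomorphism on $\mathbf f$. This homomorphism matches the inner product of $\mathbf f$ with $\pi_\sigma^{-1}\langle\,,\rangle$, and sends $\mathbf B$ bijectively to the classes of the stable pure $1$-morphisms, with suitable equivariant structures. The same holds for the $E_i$.

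For $i\ne k$ in $I$, crossings give an equivariant isomorphism $E_iF_k\cong F_kE_i$. Next let $m=\langle i,\kappa\rangle\ge0$, the other case being symmetric. We have equivariant isomorphisms
\[
E_iF_i1_\kappa\cong\prod_{j\in i}E_jF_j1_\kappa\cong\prod_{j\in i}\Bigl(F_jE_j1_\kappa\oplus\bigoplus_{r=0}^{m-1}1_\kappa\sh{m-1-2r}\Bigr),
\]
given by crossings and dotted caps, where $\sigma$ permutes the factors cyclically. Only the terms in which the same summand is chosen in every factor contribute to traces. On the term indexed by $r$ the trace is $1$, as the product of the caps with $r$ dots is invariant. Thus
\[
[E_i][F_i]1_\kappa=[F_i][E_i]1_\kappa+\sum_{r=0}^{m-1}v^{|i|(m-1-2r)}1_\kappa.
\]
Since $i\cdot i=2|i|$, we obtain a homomorphism $\chi\colon\U\to K$. It satisfies
\begin{equation}\label{iso}
\langle\chi(u),\chi(u')\rangle=\pi_\sigma\cdot(\bar u,u'),
\end{equation}
because the two sides obey the same adjunction rule and agree on $\mathbf U^-1_\kappa$.

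For $b=b_1\diamondsuit_\kappa b_2$ put $\hat b=\hat b_1\diamondsuit_\kappa\hat b_2$. This gives the stated bijection. By \eqref{tri}, $\hat b$ occurs exactly once in $\hat b_1^+\hat b_2^-1_\kappa$, and we give it the induced equivariant structure. We show that $\chi(b)=[\hat b]$, assuming this for all lower $b'$. By \eqref{tri},
\[
\chi(b)=[\hat b]+\sum_{b'\text{ lower}}g_{b'}[\hat b'],\qquad g_{b'}\in\C[v,v^{-1}].
\]
By \eqref{iso}, both $\langle[\hat b'],\chi(b)\rangle$ and $\langle\chi(b),[\hat b']\rangle$ lie in $v^{-1}\C[[v^{-1}]]$ for all lower $b'$. By almost orthonormality, the first condition forces all $g_{b'}\in v^{-1}\C[v^{-1}]$, and the second forces all $g_{b'}\in v\C[v]$. So $g_{b'}=0$. The two formulas follow.
\end{proof}

\begin{cor}\label{all}
In any symmetrizable type, the function $N(b)=N(\hat b)$ satisfies {\rm(A)--(E)}.
\end{cor}

\begin{proof}
A nonzero trace requires a nonzero space. So the inequalities in (A) and (B) follow from the symmetric case, and we may define $\gamma_{x,y}^z$ and $n_b$. If $\gamma_{x,y}^dn_d\neq0$, then $\hat x=\hat y^\sharp$ and $\hat d=d(\hat y)$, so for given $y$ there is at most one such pair $(x,d)$. The constant term of \eqref{inp} gives $\sum_d\gamma_{y^\sharp,y}^dn_d=1$. Hence there is exactly one pair. It has $x=y^\sharp$, and the integers $\gamma_{x,y}^d$ and $n_d$ are both $1$ or both $-1$. This proves (C). It also shows that $\widehat{y^\sharp}=\hat y^\sharp$, which completes (A), and that $\widehat{d(y)}=d(\hat y)$, which gives (D).

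For (E), apply the proof of Proposition \ref{DE} to $\hat x,\hat y,\hat w,\hat u$. The only choice made there was that of $\iota$, up to a scalar, and rescaling $\iota$ does not change the idempotents $e_z$. So these idempotents are compatible with $\sigma$, as are the quotient maps $p$ and the filtration of $\hat x\hat y$ by shifts. In the last paragraph of that proof, replace the graded rank of $\hat xe_{\hat y}$ by the graded trace of $\sigma$ on its image. Summands which are not $\sigma$-stable contribute nothing, and Proposition \ref{trace} turns the two computations into the two sides of (E).
\end{proof}

\section{Cells in $\U$}\label{cellsU}

We now allow any symmetrizable Cartan datum, and any root datum with a function $q$ as in \eqref{q}.

\begin{theorem}\label{main}
Let $\bc$ be a two-sided cell of $\B$.
\begin{enumerate}
\item For every $z\in\B$, the maximum
\[
N(z)=\max\{\deg c_{x,y}^z+q(\kappa)\colon \kappa\in X,\ x\in\B1_\kappa,\ y\in1_\kappa\B\}
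\]
is finite. If $z\preceq_{LR}y$ then $N(z)\ge N(y)$, with equality exactly when $z\sim_{LR}y$. The same holds for the left and right preorders.
\item {\rm(P1)} For $b\in\bc1_\lambda$ we have $a(b)=N(\bc)-q(\lambda)$.
\item For $b\in\B1_\lambda$ we have $v^{a(b)}(1_\lambda,b)\in\Z[[v^{-1}]]$. Each left cell contains exactly one element $d$ for which the constant term $n_d$ is nonzero. It satisfies $d^\sharp=d$ and $n_d=\pm1$, and $n_d=1$ in symmetric type.
\item {\rm(P2)} The elements $n_dt_d$, for $d\in\cD\cap\bc$, form a generalized unit of the associative ring $J_\bc$. The left ideal $J_\bc t_d$ is spanned by the left cell of $d$. The structure constants satisfy $\gamma_{x,y}^z=\gamma_{y,z^\sharp}^{x^\sharp}$.
\item {\rm(P3)} For $x,w\in\B$ and $y,u\in\bc$, and independent indeterminates $v,v'$,
\[
\sum_{z\in\bc}c_{x,y}^z(v)\,c_{z,w}^u(v')=\sum_{z\in\bc}c_{x,z}^u(v)\,c_{y,w}^z(v').
\]
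\end{enumerate}
\end{theorem}

\begin{proof}
Suppose first that the simple roots are independent, so that Corollary \ref{all} applies. By Corollary \ref{cyc}(3) we have $\gamma_{z,d(z)}^z\ne0$. So the bound in (A) is attained, and $N$ is given by the formula in (1).

For a general root datum, lift a coset of the root lattice to one with independent roots, and pull back $q$. The formula shows that $N$ does not depend on the lift, and (A)--(E) descend. So in all cases we may use these properties and Corollary \ref{cyc}.

Since $\gamma_{y^\sharp,y}^{d(y)}$ and $\gamma_{y,d(y)}^y$ are nonzero, $y\sim_Ld(y)$. Suppose $z\preceq_Ly$ and $N(z)=N(y)$. By (A), $N$ is constant along a chain from $y$ to $z$, so (D) gives $d(z)=d(y)$ and hence $z\sim_Ly$. Thus the left cells are the fibres of the map $d\colon\B\to\cD$. Applying $\sharp$ gives the statement for right cells. The statement for two-sided cells follows by treating each step of a chain separately. This proves (1).

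For $b\in\bc1_\lambda$, (A) gives $a(b)\le N(\bc)-q(\lambda)$, and $c_{b,d(b)}^b$ attains this bound. This is (2). Then (3) follows from (B), (C) and Corollary \ref{cyc}(3). By (2), the structure constants of $J_\bc$ are the $\gamma_{x,y}^z$, and by Corollary \ref{cyc}(2) these vanish unless $x,y,z$ lie in one two-sided cell. So (4) is a restatement of Corollary \ref{cyc}.

For (5), extend scalars to $\Z[v^{\pm1},v'^{\pm1}]$ and identify $\U_\bc$ with $J_\bc$. Write $x\cdot t$ for the left action, using $v$, and $t\ast w$ for the right action, using $v'$. By (E) and its image under $\sharp$, we have $x\cdot(tt')=(x\cdot t)t'$ and $(tt')\ast w=t(t'\ast w)$. Let $e$ be the member of the generalized unit with $et_y=t_y$. Then
\[
(x\cdot t_y)\ast w=\bigl((x\cdot e)t_y\bigr)\ast w=(x\cdot e)(t_y\ast w)=x\cdot\bigl(e(t_y\ast w)\bigr)=x\cdot(t_y\ast w).\qedhere
\]
\end{proof}

For the cells which contain an idempotent $1_\kappa$, the theorem gives the same formula for $a$ as in the affine case \cite{BN}.

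\begin{prop}\label{idem}
Let $\kappa\in X$.
\begin{enumerate}
\item The element $1_\kappa$ is distinguished, and its left cell is $\{b\in\B1_\kappa\colon a(b)=0\}$. If $1_\kappa\in\bc$, then $a(b)=q(\kappa)-q(\lambda)$ for all $b\in\bc1_\lambda$.
\item Suppose that $q$ attains its maximum on the weights of $\U_\bc$ at $\kappa$, and that $\kappa$ or $-\kappa$ is conjugate under the Weyl group to a dominant weight. Then $1_\kappa\in\bc$.
\end{enumerate}
\end{prop}

\begin{proof}
We have $(1_\kappa,1_\kappa)=1$, so $a(1_\kappa)=0$ and $1_\kappa\in\cD$ by Theorem \ref{main}(3). If $b\in\B1_\kappa$ has $a(b)=0$, then $(1_\kappa,d(b))$ has nonzero constant term, so $d(b)=1_\kappa$. The rest of (1) follows from Theorem \ref{main}(2).

As $q\le N(\bc)$ on its weights, the left module $\U_\bc$ is integrable. Suppose $\kappa$ is dominant, the antidominant case being symmetric. Then $q(\kappa+\alpha_i)>q(\kappa)$ for all $i$, so every vector of weight $\kappa$ is a highest weight vector. Choose $d\in\cD\cap1_\kappa\bc$. If $d\ne1_\kappa$, then $d=b_1\diamondsuit_\kappa b_2$ with $b_1\ne1$, and $d$ kills the highest weight vector of $\Lambda_\kappa$ \cite[25.2.1]{L93}. This contradicts $\gamma_{d,d}^d\neq0$. So $1_\kappa\in\bc$.

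The weights of $\U_\bc$ and the function $q$ are invariant under the Weyl group. So in general the case just treated gives $N(\bc)=q(\kappa)$, and (1) applies to any element of $\bc1_\kappa$.
\end{proof}

In finite type, and in affine type at level zero, the two-sided cells correspond to the Weyl group orbits of weights \cite{L95,M,BN}. This is false in general, even when the Cartan matrix is nonsingular.

\begin{example}\label{hyp}
Let $I=\{1,2\}$ be symmetric with $1\cdot2=-m$, where $m\ge3$, and write weights as pairs $(\langle1,\lambda\rangle,\langle2,\lambda\rangle)$. Put
\[
\lambda=(m,2-2m),\qquad\mu=\lambda-\alpha_1-\alpha_2=(2m-2,-m).
\]
Then $q(\lambda)=q(\mu)$. The simple reflections preserve the divisibility of the first coordinate by $m$, so $\lambda$ and $\mu$ are not conjugate. We claim that $1_\lambda$ and $1_\mu$ lie in the same two-sided cell.

Let $b=F_2F_11_\lambda$ and $d=d(b)$, and suppose $a(b)>0$. Then $d\ne1_\lambda$, and the coefficient of $d$ in $b^\sharp b=E_1E_2F_2F_11_\lambda$ has positive degree. By \eqref{tri}, $d=\theta_i\diamondsuit_\lambda\theta_i$ for some $i$, that is, $d$ is $F_1E_11_\lambda$ or $E_2F_21_\lambda$. Both kill the generator of ${}^\omega\Lambda_{(0,2m-2)}\otimes\Lambda_{(m,0)}$, while $b$ does not. The annihilator of this generator in $\U1_\lambda$ is spanned by elements of $\B$ \cite[25.2.1]{L93}, so this contradicts $b\sim_Ld$. Hence $a(b)=0$, and then $a(b^\sharp)=0$ too. By Proposition \ref{idem}, $1_\lambda\sim_Lb\sim_R1_\mu$.
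\end{example}

\begin{remark}\label{open}
Two questions are not settled here. The first is whether every two-sided cell contains an idempotent $1_\kappa$, or equivalently whether $a$ takes the value $0$ on every two-sided cell. This is true in finite and affine type. A positive answer would make the formula for $a$ in Proposition \ref{idem} valid for all cells. The second is whether the sign $n_d=-1$ can occur in a non-symmetric indefinite type.
\end{remark}

\begin{thebibliography}{MMMTZ}

\bibitem[BBD]{BBD} A. Beilinson, J. Bernstein, P. Deligne, \textit{Faisceaux pervers}, Ast\'erisque 100 (1982).

\bibitem[BHLW]{BHLW} A. Beliakova, K. Habiro, A. Lauda, B. Webster, \textit{Cyclicity for categorified quantum groups}, J. Algebra 452 (2016).

\bibitem[BN]{BN} J. Beck, H. Nakajima, \textit{Crystal bases and two-sided cells of quantum affine algebras}, Duke Math. J. 123 (2004), 335--402.

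\bibitem[Br]{Br} J. Brundan, \textit{On the definition of Kac--Moody 2-category}, Math. Ann. 364 (2016).

\bibitem[EW]{EW} B. Elias, G. Williamson, \textit{Relative hard Lefschetz for Soergel bimodules}, arXiv:1607.03271.

\bibitem[FH1]{FH1} J. Fang, X. He, \textit{Thickening realization and positivity properties of canonical bases}, arXiv:2609.06676.

\bibitem[FH2]{FH2} J. Fang, X. He, \textit{Multiplication from comultiplication in modified quantum groups}, arXiv:2611.41487.

\bibitem[K]{K} M. Kashiwara, \textit{Crystal bases of modified quantized enveloping algebra}, Duke Math. J. 73 (1994).

\bibitem[KL]{KL} M. Khovanov, A. Lauda, \textit{A diagrammatic approach to categorification of quantum groups III}, arXiv:0807.3250.

\bibitem[Le]{Le} S.-H. Lee, \textit{The crystal of the categorified quantum group}, arXiv:2609.30073.

\bibitem[L87]{L87} G. Lusztig, \textit{Cells in affine Weyl groups II}, J. Algebra 109 (1987).

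\bibitem[L93]{L93} G. Lusztig, \textit{Introduction to quantum groups}, Birkh\"auser, 1993.

\bibitem[L95]{L95} G. Lusztig, \textit{Quantum groups at $v=\infty$}, in: Functional analysis on the eve of the 21st century, Vol. 1, Birkh\"auser, 1995.

\bibitem[L03]{L03} G. Lusztig, \textit{Hecke algebras with unequal parameters}, CRM Monograph Series 18, Amer. Math. Soc., 2003.

\bibitem[M]{M} K. McGerty, \textit{Cells in quantum affine $\mathfrak{sl}_n$}, arXiv:math/0209055.

\bibitem[Mc]{Mc} P. McNamara, \textit{Folding KLR algebras}, arXiv:1603.05768.

\bibitem[MM]{MM} V. Mazorchuk, V. Miemietz, \textit{Cell 2-representations of finitary 2-categories}, Compos. Math. 147 (2011).

\bibitem[MMMTZ]{MMMTZ} M. Mackaay, V. Mazorchuk, V. Miemietz, D. Tubbenhauer, X. Zhang, \textit{Simple transitive 2-representations of Soergel bimodules for finite Coxeter types}, Proc. London Math. Soc. 126 (2023).

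\bibitem[R08]{R08} R. Rouquier, \textit{2-Kac--Moody algebras}, arXiv:0812.5023.

\bibitem[R12]{R12} R. Rouquier, \textit{Quiver Hecke algebras and 2-Lie algebras}, Algebra Colloq. 19 (2012).

\bibitem[VV]{VV} M. Varagnolo, E. Vasserot, \textit{Canonical bases and KLR-algebras}, J. reine angew. Math. 659 (2011).

\bibitem[W15]{W15} B. Webster, \textit{Canonical bases and higher representation theory}, Compos. Math. 151 (2015).

\bibitem[W16]{W16} B. Webster, \textit{Unfurling Khovanov--Lauda--Rouquier algebras}, arXiv:1603.06311.

\end{thebibliography}

\end{document}
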